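\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\diff}{\mathsf{diff}}
\newcommand{\Dt}{t\frac{{\rm d}}{{\rm d}t}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
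\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{A viscous vortex dipole on the diffusive time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Navier-Stokes flow generated by two point vortices with
circulations $\pm\Gamma$ at distance $d$. Dolce and Gallay proved that, when the
Reynolds number $\mathrm{Re}=\Gamma/\nu$ is large, this flow is described by two
Lamb-Oseen vortices, with relative error $\cO(\nu t/d^2)$, during
$\mathrm{Re}^\sigma$ turnover times for any $\sigma<1$. We show that the same
estimate holds for all times and all Reynolds numbers, with a universal constant.
The dipole therefore travels a distance proportional to $\mathrm{Re}$. We also
justify the expansions of its shape and speed in powers of the aspect ratio, to
every order, up to a fixed fraction of the diffusion time. On this time scale the
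dipole cannot be located by its center of vorticity, which we prove to fall behind
the cores because of a wake.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two nearby vortices of equal strength and opposite signs propel each other along a
straight line. In a slightly viscous fluid, simulations show that such a dipole
passes slowly through a family of almost steady states while its cores spread, and
that it leaves a thin tail of vorticity behind \cite{DelRos,KrXu}. One expects
the cores to remain nearly Gaussian until their size is comparable to their
distance, however small the viscosity is. This paper gives a proof of that fact.

We consider the vorticity equation
\begin{equation}\label{eq:NS}
  \partial_t\omega+u\cdot\nabla\omega \,=\, \nu\Delta\omega\,, \qquad
  u \,=\, \nabla^\perp\Delta^{-1}\omega\,, \qquad x\in\RR^2\,,\quad t>0\,,
\end{equation}
where $x^\perp=(-x_2,x_1)$ and $\Delta^{-1}$ is the convolution with
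$(2\pi)^{-1}\log|x|$. Given $\Gamma,d>0$, we denote by $\omega$ the unique
solution \cite{GaGa} issued from the pair of Dirac masses
\begin{equation}\label{eq:data}
  \omega^{in} \,=\, \Gamma\,\delta_{(-d/2,0)}-\Gamma\,\delta_{(d/2,0)}\,.
\end{equation}
The aspect ratio, the inverse Reynolds number, and the two natural time scales are
\[
  \eps \,=\, \frac{\sqrt{\nu t}}{d}\,, \qquad \delta \,=\, \frac{\nu}{\Gamma}\,, \qquad
  T_\adv \,=\, \frac{d^2}{\Gamma}\,, \qquad
  T_\diff \,=\, \frac{d^2}{\nu} \,=\, \frac{T_\adv}{\delta}\,.
\]
Writing $\widetilde x=(-x_1,x_2)$, we define the dipole with profile $Q$ at height
$z$ by
\[
  \omega[Q,z](x,t) \,=\, \frac{\Gamma}{\nu t}\,
  Q\Bigl(\frac{\widetilde x-(d/2,z)}{\sqrt{\nu t}}\Bigr)
  -\frac{\Gamma}{\nu t}\,Q\Bigl(\frac{x-(d/2,z)}{\sqrt{\nu t}}\Bigr)\,.
\]
The Lamb-Oseen profile is $G(\xi)=(4\pi)^{-1}\e^{-|\xi|^2/4}$. Let $\bar Z(t)$ be
the height of the center of mass of the vorticity that comes from one of the two
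point vortices, see \eqref{def:Zbar}. To our knowledge, the best available result
is the following.

\begin{theorem}\label{thm:DG} {\bf \cite{DG}}
For each $\sigma\in[0,1)$ there are $C_\sigma,\delta_\sigma>0$ such that, if
$\delta\le\delta_\sigma$,
\begin{equation}\label{eq:DG}
  \frac1\Gamma\,\bigl\|\omega(t)-\omega[G,\bar Z(t)]\bigr\|_{L^1} \,\le\,
  C_\sigma\,\frac{\nu t}{d^2}\,, \qquad 0<t<T_\adv\,\delta^{-\sigma}\,.
\end{equation}
On that interval $\bar Z'=\frac{\Gamma}{2\pi d}\bigl(1-2\pi\alpha\eps^4+
\cO(\eps^5+\delta^2\eps+\delta\eps^2)\bigr)$, where $\alpha\approx22.24$.
\end{theorem}

In \eqref{eq:DG} one has $\eps^2<\delta^{1-\sigma}$, so that the cores shrink to
points as $\delta\to0$. It is asked in the introduction of \cite{DG} whether the
Lamb-Oseen approximation is valid under the sole condition $\nu t\ll d^2$. To answer
this question for the dipole we need another notion of center. We fix once and for
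all two smooth odd functions $\vartheta,\theta:\RR\to\RR$, bounded with all their
derivatives, such that
\[
  \vartheta'\ge0\,, \quad \vartheta=1 ~\text{ on } [\tfrac14,\infty)\,, \qquad\quad
  \theta'>0\,, \quad \theta(s)=s ~\text{ on } [-1,1]\,,
\]
and we set $\phi(x)=\vartheta(x_1)\theta(x_2)$. The {\em localized center} $Z(t)$ is
defined by
\begin{equation}\label{def:Z}
  \int_{\RR^2}\phi\Bigl(\frac{x-Z(t)e_2}{d}\Bigr)\,\omega(x,t)\dd x \,=\, 0\,.
\end{equation}
We check in Section~\ref{ssec22} that this determines a unique smooth function of
$t>0$. Our main result removes both restrictions in Theorem~\ref{thm:DG}.

\begin{theorem}\label{thm:main}
There exist universal constants $C,\eps_0>0$ such that, for all $\Gamma,d,\nu>0$, the
solution of \eqref{eq:NS}, \eqref{eq:data} satisfies
\begin{equation}\label{eq:main}
  \frac1\Gamma\,\bigl\|\omega(t)-\omega[G,Z(t)]\bigr\|_{L^1} \,\le\,
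  C\,\frac{\nu t}{d^2}\,, \qquad \text{for all } t>0\,.
\end{equation}
Moreover $Z(t)\to0$ as $t\to0$, and
\begin{equation}\label{eq:speed}
  \Bigl|\frac{2\pi d}{\Gamma}\,Z'(t)-1+2\pi\alpha\eps^4\Bigr| \,\le\,
  C\bigl(\eps^6+\delta\eps^4\bigr)\,, \qquad 0<t\le\eps_0^2\,T_\diff\,.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:main}
The bound \eqref{eq:main} is trivial once $t$ is comparable to $T_\diff$. Its
content is the endpoint $\sigma=1$, at which the dipole has covered a distance of
order $d/\delta$. For small $\eps$ and $\delta$ the rate $\nu t/d^2$ is optimal,
whatever height is chosen, see Remark~\ref{rem:opt}. The correction
$-2\pi\alpha\eps^4$ was computed in \cite{HNF}. In \eqref{eq:speed} it dominates the
error as soon as $\eps$ and $\delta$ are small, with no relation between them.
\end{remark}

The approximation can be continued to any order on the same time interval. Let
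$\Omega_j^E$ and $\zeta_j^E$ be the inviscid profiles and speed coefficients
constructed in \cite{DG}. They depend on no parameter, and their properties are
recalled in Proposition~\ref{prop:DG}.

\begin{theorem}\label{thm:orders}
For every integer $m\ge2$ there exists $C_m>0$ such that, for all $\Gamma,d,\nu>0$
and $0<t\le\eps_0^2\,T_\diff$,
\begin{align}
  \frac1\Gamma\,\Bigl\|\omega(t)-\omega\Bigl[G+\sum_{j=2}^m\eps^j\Omega_j^E\,,Z(t)\Bigr]
  \Bigr\|_{L^1} \,&\le\, C_m\bigl(\eps^{m+1}+\delta\eps^2\bigr)\,, \label{eq:orders1}\\
  \Bigl|\frac{2\pi d}{\Gamma}\,Z'(t)-1-\sum_{j=1}^m\eps^j\zeta_j^E\Bigr| \,&\le\,
  C_m\bigl(\eps^{m+1}+\delta\eps^4\bigr)\,. \label{eq:orders2}
\end{align}
\end{theorem}

The corresponding bound in \cite[Theorem~4.1]{DG} has $\delta^{-1}\eps^{m+1}$ in
place of $\eps^{m+1}$, and gives no information as $\delta\to0$ for fixed $\eps$.
Our last result shows that the change of center is necessary: with the center of
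vorticity, estimate \eqref{eq:DG} is false for $\sigma=1$.

\begin{theorem}\label{thm:wake}
There exist $C_1,\delta_1,\eps_1>0$ such that, if $\delta\le\delta_1$ and
$\eps\le\eps_1$,
\begin{equation}\label{eq:wake}
  \frac{Z(t)-\bar Z(t)}{d} \,\ge\, \frac1\delta\,\e^{-C_1/\eps^2}-C_1\,.
\end{equation}
If in addition $t\ge2C_1T_\diff/\log(1/\delta)$, then
$\|\omega(t)-\omega[G,\bar Z(t)]\|_{L^1}\ge3\Gamma$.
\end{theorem}

The proof of Theorem~\ref{thm:DG} uses a quadratic functional that is almost
conserved by the linearized Euler flow. Each defect in this conservation is
multiplied by $\delta^{-1}$, which is why $\eps$ must be bounded by a power of
$\delta$. We use instead the full energy-Casimir functional of the flow in the
half-plane $x_1>0$. Advection conserves it exactly, so that $\delta^{-1}$ never
appears. The difficulty is then to control the effect of diffusion, and this is
done in three steps.

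First, we choose a time-dependent Casimir that matches the dipole in its core and
is modified at low vorticity levels. The resulting functional controls both the wake
and the circulation lost through the axis. Up to a term that is linear in the
perturbation, diffusion makes it grow at most like $t^{K_0}$, where $K_0$ is {\em
independent of the order of the expansion}. Second, the linear term, which is much
too large to be estimated directly, is shown to be essentially the time derivative
of a quantity of size $\delta$. Third, the result of \cite{DG} is used until
$\eps^N=\delta$. After that time the source terms are of size $\eps^N$, and if $N$
is large this power of $t$ outruns $t^{K_0}$. No coercivity of the dissipation is
needed in this later stage.

The vanishing viscosity limit for concentrated vortices was studied on fixed or
logarithmic time intervals in \cite{Mar98,Gallay11,CeSeis}. Powers of the Reynolds
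number were reached by Gallay and \v{S}ver\'ak \cite{GSring} for vortex rings, using
their analysis \cite{GSarnold} of Arnold's variational principle \cite{Arnold}. We
rely on their coercivity estimate, as well as on the approximate solution and the
stability theorem of \cite{DG}. The range $\sigma<1$ has since been obtained for
general pairs \cite{ZZ} and for vortex crystals \cite{DD}; see \cite{DT} for a recent
account and for self-similar triangles. Our argument uses the sign of the vorticity
in a half-plane, and does not cover these rotating configurations.

Nonlinear energy methods in a half-plane are well established for inviscid dipoles
\cite{BNL,AbeChoi,CJY}. The way our functional penalizes the vorticity that leaves
the core comes from that theory, see for instance \cite{ChZh}. The removal of the
linear term is an instance of the perturbed test function method of averaging theory,
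and the idea of beating a fixed growth rate with a high order approximation is
familiar from Grenier's work \cite{Grenier}.

\section{The rescaled equation in a half-plane}\label{sec:setup}

In this section we reduce the problem to the evolution of a single positive vortex,
and we compute the speed of the localized center. By scaling we assume from now on
that $d=\nu=1$, so that $\Gamma=1/\delta$ and $t=\eps^2$.

\subsection{Sign and concentration of the vorticity}\label{ssec21}

Let $\rho$ be the solution of $\partial_t\rho+u\cdot\nabla\rho=\Delta\rho$ whose
initial value is the unit mass at $e_1/2$. By symmetry
\begin{equation}\label{def:Zbar}
  \omega=-\Gamma v\,, \quad\text{where}\quad v(x,t)=\rho(x,t)-\rho(\widetilde x,t)\,,
  \qquad\text{and we set}\quad \bar Z(t)=\int_{\RR^2}x_2\,\rho\dd x\,.
\end{equation}
The function $\rho$ is smooth and positive, has unit mass, and satisfies
\begin{equation}\label{eq:gauss}
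  \rho(x,t) \,\le\, C(\delta)\,t^{-1}\e^{-|x-e_1/2|^2/(8t)}\,,
\end{equation}
where $C(\delta)$ is bounded if $\delta$ is bounded from below, see \cite{CL} and
\cite[Section~2]{GGL}. By parabolic regularity, $\rho(\cdot,t)$ is a Schwartz
function for $t>0$.

Since $u$ is divergence free, the comparison principle of \cite[Section~4]{GGL}
applies. It states that, for $0<t'<t$, the mass of $\rho(t)$ in a set $T$ is at most
the mass of $\e^{(t-t')\Delta}\rho(t')^\#$ in the centered disk of area $|T|$, where
$\#$ is the symmetric decreasing rearrangement. Letting $t'\to0$ we get, for all
$\delta>0$,
\begin{equation}\label{eq:dom}
  \int_T\rho(x,t)\dd x \,\le\, 1-\e^{-|T|/(4\pi t)}\,, \qquad\text{hence}\quad
  \rho(x,t)\,\le\,\frac{1}{4\pi t}\,.
\end{equation}

In the half-plane $\Pi=\{x_1>0\}$, the function $v$ solves the same linear equation
as $\rho$, with Dirichlet boundary condition. The integral over $\Pi$ of its negative
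part is nonincreasing and tends to zero as $t\to0$, so that $v\ge0$. Using the
conservation of $\int x_1\omega\dd x$ and the strong maximum principle, we find
\begin{equation}\label{eq:v}
  0<v\le\rho ~\text{ in } \Pi\,, \qquad
  \int_\Pi x_1v\dd x \,=\, \int_{\RR^2}x_1\rho\dd x \,=\, \frac12\,.
\end{equation}

\subsection{The localized center and its speed}\label{ssec22}

As $\phi$ is odd in $x_1$, condition \eqref{def:Z} means that $Z(t)$ is a zero of
\begin{equation}\label{def:J}
  J(z,t) \,=\, \int_{\RR^2}\phi(x-ze_2)\rho\dd x \,=\, \int_\Pi\phi(x-ze_2)\,v\dd x\,.
\end{equation}
By \eqref{eq:v} we have $\partial_zJ<0$, and $J$ has opposite signs as
$z\to\pm\infty$. Thus $Z$ is well defined and smooth. We write
$Z'=\zeta/(2\pi\delta)$ and introduce the variables $y$ and $\xi$ by
\[
  y \,=\, x-Z(t)e_2 \,=\, \tfrac12e_1+\eps\xi\,.
\]
Throughout the paper $y$, and in particular $y_1=\frac12+\eps\xi_1$, is regarded as a
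function of $(\xi,t)$. The half-plane becomes $\Pi_\eps=\{\xi:y_1>0\}$, and the
reflection becomes $\xi^*=\widetilde\xi-\eps^{-1}e_1$. We set
\[
  \Omega(\xi,t)=t\rho(x,t) ~\text{ for } \xi\in\RR^2\,, \qquad
  f(\xi,t)=tv(x,t)=\Omega(\xi,t)-\Omega(\xi^*,t) ~\text{ for } \xi\in\Pi_\eps\,,
\]
and we extend $f$ by zero. Unless otherwise indicated, integrals are taken with
respect to $\xi$. We have
\begin{equation}\label{eq:f}
  0\le f\le\frac1{4\pi}\,, \qquad \int f\le1\,, \qquad \int y_1f=\frac12\,, \qquad
  \int\phi(y)f=0\,.
\end{equation}

The stream function generated by a vorticity $q$ and its mirror image is
\[
  \psi_q(\xi) \,=\, \frac1{2\pi}\int\log\frac{|\xi-\eta|}{|\xi-\eta^*|}\,q(\eta)\dd\eta\,.
\]
If $q$ is supported in $\overline{\Pi_\eps}$, then $\Delta\psi_q=q$ in $\Pi_\eps$ and
$\psi_q=0$ on the boundary. For such $q$ we denote
\[
  E[q] \,=\, -\frac12\int q\,\psi_q \,\ge\, 0\,, \qquad \|q\|_* \,=\, \int(1+y_1)|q|\,.
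\]
For $\xi,\eta\in\Pi_\eps$ one has $|\xi-\eta|\le|\xi-\eta^*|\le|\xi-\eta|+2y_1(\eta)/\eps$.
Since the logarithm is locally square integrable, it follows that, for
$\eps\le\frac12$ and an absolute constant $K$,
\begin{equation}\label{eq:psibd}
  \|\psi_q\|_{L^\infty} \,\le\, K\bigl(\log(1/\eps)\,\|q\|_*+\|q\|_{L^2}\bigr)\,.
\end{equation}

A dot denotes the derivative $t\partial_t$ at fixed $\xi$, so that $\dot\eps=\eps/2$.
We also use the notation $\{q_1,q_2\}=\nabla^\perp q_1\cdot\nabla q_2$,
$\cL=\Delta+\frac12\xi\cdot\nabla+1$, and $\cL^*=\Delta-\frac12\xi\cdot\nabla$. Both
$q=\Omega$ in $\RR^2$ and $q=f$ in $\Pi_\eps$ solve
\begin{equation}\label{eq:resc}
  \dot q \,=\, \cL q+\frac1\delta\Bigl\{\psi_q+\frac{\zeta}{2\pi}\,y_1\,,\,q\Bigr\}\,.
\end{equation}
Let $\varphi(\xi,t)$ be a smooth test function with bounded $\xi$-derivatives, which
is odd under $\xi\mapsto\xi^*$. In both cases
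\begin{equation}\label{eq:weak}
  \Dt\int\varphi\,q \,=\, \int(\dot\varphi+\cL^*\varphi)\,q
  -\frac1\delta\int q\,\Bigl\{\psi_q+\frac{\zeta}{2\pi}\,y_1\,,\,\varphi\Bigr\}\,.
\end{equation}
For any bounded and rapidly decaying $q$, the usual symmetrization \cite{Schochet}
gives
\begin{equation}\label{eq:sym}
  \int q\,\{\psi_q,\varphi\} \,=\, -\frac1{2\pi}\iint\cK_\varphi(\xi,\eta)\,q(\xi)q(\eta)\,,
  \qquad |\cK_\varphi|\le\|\nabla^2\varphi\|_{L^\infty}\,,
\end{equation}
where
\[
  \cK_\varphi(\xi,\eta) \,=\,
  \frac{(\xi-\eta^*)^\perp\cdot(\nabla\varphi(\xi)-\nabla\varphi(\eta^*))}{2|\xi-\eta^*|^2}
  -\frac{(\xi-\eta)^\perp\cdot(\nabla\varphi(\xi)-\nabla\varphi(\eta))}{2|\xi-\eta|^2}\,.
\]

We apply this with $\varphi=\phi(y)$, for which the left-hand side of \eqref{eq:weak}
vanishes. Setting $\cK=\eps^{-2}\cK_\varphi$ and $\cV[q]=\iint\cK(\xi,\eta)q(\xi)q(\eta)$,
we obtain the formula for the speed
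\begin{equation}\label{eq:zeta}
  \zeta\int(\partial_2\phi)(y)\,q \,=\, \cV[q]+2\pi\delta\int(\Delta\phi)(y)\,q\,,
  \qquad q=\Omega ~\text{ or }~ q=f\,.
\end{equation}
The kernel $\cK$ is bounded by an absolute constant. For $|\xi|,|\eta|\le1/(4\eps)$ we
have $\phi(y)=\eps\xi_2$ and, in complex notation,
$\cK=\Re\,(1+\eps(\xi+\bar\eta))^{-1}$. Consequently, for all $n\ge1$,
\begin{equation}\label{eq:Kexp}
  \Bigl|\cK(\xi,\eta)-\sum_{j<n}(-\eps)^j\Re\,(\xi+\bar\eta)^j\Bigr| \,\le\,
  C_n\,\eps^n(|\xi|+|\eta|)^n\,, \qquad \xi,\eta\in\RR^2\,.
\end{equation}

\section{The approximate solution and its Casimir}\label{sec:app}

We first state the results that we take from \cite{DG} and \cite{GSring}. We then
build a convex function $\beta$ such that the approximate solution is almost a
constrained critical point of $\int\beta(q)-E[q]$.

\subsection{Known results}\label{ssec31}

Let $\cZ$ be the space of smooth functions $q$ such that every derivative of $q/G$
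grows at most polynomially. We write $\|q\|_{(n)}=\int(1+|\xi|)^n|q|$.

\begin{proposition}\label{prop:DG} {\bf \cite[Section~3]{DG}}
There exist profiles $\Omega_j^E,\Omega_j^{NS}\in\cZ$, numbers
$\zeta_j^E,\zeta_j^{NS}$, and smooth functions $F_j:(0,\infty)\to\RR$, all independent
of $\eps$ and $\delta$, with the following properties. For $M\ge2$ set
\begin{align*}
  \Omega^E&=G+\sum_{j=2}^M\eps^j\Omega_j^E\,, &
  \zeta^E&=1+\sum_{j=1}^{M-1}\eps^j\zeta_j^E\,, &
  \Phi^E&=\psi_{\Omega^E}+\frac{\eps\zeta^E}{2\pi}\,\xi_1+\frac1{2\pi}\log\frac1\eps\,,\\
  \Omega^{NS}&=\sum_{j=2}^M\eps^j\Omega_j^{NS}\,, &
  \zeta^{NS}&=\sum_{j=1}^{M-1}\eps^j\zeta_j^{NS}\,, &
  \Phi^{NS}&=\psi_{\Omega^{NS}}+\frac{\eps\zeta^{NS}}{2\pi}\,\xi_1\,,
\end{align*}
and $F=F_0+\sum_{j=2}^M\eps^jF_j$.
\begin{itemize}
\item[i)] All $\Omega_j^E,\Omega_j^{NS}$ have zero mass and zero first moments, and
$\Omega_j^E$ is even in $\xi_2$. For $j=2,3$, $\Omega_j^E$ is a radial function times
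$\cos(j\arg\xi)$, and $\alpha=\frac1\pi\int(\xi_2^2-\xi_1^2)\Omega_2^E>0$.
\item[ii)] The functions $\Phi^E$ and $\eps^{-2}\Phi^{NS}$ are smooth in $(\eps,\xi)$ up
to $\eps=0$. Their derivatives grow at most polynomially in $\xi$, uniformly for small
$\eps$.
\item[iii)] The Taylor polynomial of order $M$ of $\Phi^E+F(\Omega^E)$ at $\eps=0$
vanishes. Each function $s^nF_j^{(n)}(s)$ is bounded on $(0,1]$ by a multiple of a
power of $1+|\log s|$, and
\[
  sF_0'(s) \,=\, \frac{1-4\pi s}{4\pi\log(1/(4\pi s))}\,, \qquad
  A(\xi) \,:=\, F_0'(G(\xi)) \,=\, \frac{4}{|\xi|^2}\bigl(\e^{|\xi|^2/4}-1\bigr)\,.
\]
\item[iv)] For some $C$ and $n$ depending on $M$,
\[
  \bigl|\cL\Omega^E-\dot\Omega^E+\{\Phi^E,\Omega^{NS}\}+\{\Phi^{NS},\Omega^E\}\bigr|
  \,\le\, C\eps^{M+1}(1+|\xi|)^n\,G\,.
\]
\end{itemize}
\end{proposition}

In \cite{DG}, property i) is contained in Hypotheses~3.1 and Section~3.4, property ii)
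follows from the expansion of the mirror stream function in Section~3.1, and iii) is
proved in Section~3.5. The expression in iv) is the coefficient of $\delta$ in the
remainder of the approximate solution, which is estimated in Section~3.3.

Let $\bar\Omega(\xi,t)=t\rho\bigl((\frac12,\bar Z(t))+\eps\xi,t\bigr)$. This translate of
$\Omega$ has zero first moments, and is the rescaled vorticity studied in \cite{DG}.

\begin{theorem}\label{thm:DGw} {\bf \cite[Theorem~4.1]{DG}}
Let $\sigma\in[0,1)$ and $M>(3+\sigma)/(1-\sigma)$. There is $\delta_0\in(0,1)$ such
that, if $\delta\le\delta_0$ and $\eps^2<\delta^{1-\sigma}$, then for all $n\in\NN$
\[
  \|\bar\Omega-\Omega^E-\delta\Omega^{NS}\|_{(n)} \,\le\,
  C_{n,\sigma,M}\bigl(\delta^{-1}\eps^{M+1}+\delta\eps^2\bigr)\,.
\]
\end{theorem}

The estimate is proved there in an $L^2$ norm whose weight is bounded from below by a
fixed stretched exponential \cite[Section~4.2]{DG}. That norm dominates each
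$\|\cdot\|_{(n)}$.

\begin{proposition}\label{prop:GS} {\bf \cite[Proposition~4.5]{GSring}}
There are absolute constants $\kappa\in(0,1)$ and $K>0$ such that, whenever
$\int Aq^2<\infty$,
\[
  -\int q\,\Delta^{-1}q \,\le\, (1-\kappa)\int Aq^2+K\Bigl|\int q\,\Bigr|^2
  +K\Bigl|\int\xi q\,\Bigr|^2.
\]
\end{proposition}

\subsection{Conventions and truncation}\label{ssec32}

Until the end of Section~\ref{sec:nonlin} we fix an integer $N\ge4$ and set
\[
  M=4N\,, \qquad R=\log(1/\eps)\,, \qquad D=\{|\xi|\le R\}\,.
\]
We always assume that $\eps\le\eps_N$, where $\eps_N>0$ is small and depends only on
$N$. It is essential to distinguish two kinds of constants. The letter $K$ denotes
{\em absolute} constants, whereas $C$ and the constants in $\cO(\cdot)$ may depend on
$N$. None of them depends on $\delta$ or $t$. We write $o(1)$ for a quantity that tends
to zero with $\eps$ for fixed $N$, uniformly in all other variables, and
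$\cO(\eps^\infty)$ for a quantity that is $\cO(\eps^n)$ for all $n$. Note that
$\eps R^n=o(1)$ and $\e^{-R^2/n}=\cO(\eps^\infty)$ for every $n\ge1$.

Let $\chi:\RR\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on
$[2,\infty)$. On the disk $|\xi|\le2R^2$ we have $\Omega^E/G=1+o(1)$ in the $C^2$ norm.
We define
\[
  g \,=\, \chi(|\xi|/R^2)^2\,\Omega^E\,, \qquad r \,=\, \cL g-\dot g\,.
\]
Then $0\le g\le2G$, and $g$ is even in $\xi_2$ and compactly supported in $\Pi_\eps$. The
difference $g-\Omega^E$ and its time derivative are $\cO(\eps^\infty)$ in the Schwartz
space. Since $\cL G=0$ we have $r=\cO(\eps^2)$ in that space, and property i) gives
\begin{equation}\label{eq:gmom}
  \Bigl|\int g-1\Bigr|+\Bigl|\int y_1g-\frac12\Bigr|+\Bigl|\int r\,\Bigr|
  +\Bigl|\int\xi_1r\,\Bigr| \,=\, \cO(\eps^\infty)\,.
\end{equation}
Outside $D$, the functions $g$, $r$, $\nabla g$ and $\nabla\sqrt g$ are
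$\cO(\eps^\infty)$.

\subsection{The Casimir}\label{ssec33}

Arnold's method suggests taking $\beta'=F$. But $F_0(s)\to-\infty$ as $s\to0$, so that a
very dilute wake would make $\int\beta(f)$ arbitrarily negative. We therefore make
$\beta''$ integrable at the origin. For $0<s\le1$ let $\lambda=\lambda(s)=1+\log(1/s)$,
and set
\[
  p(s) \,=\, \varpi\Bigl(\frac{\lambda}{R^2}\Bigr)\,s\,\Bigl(F_0'(s)+
  \chi\Bigl(\frac{\lambda}{R^4}\Bigr)(F-F_0)'(s)\Bigr)\,, \qquad
  \varpi(z)=\chi(z)+\frac{1-\chi(z)}{z}\,.
\]
We define $a$, $\beta$, $P$ and $B$ by
\[
  \beta''=a=\frac{p}{s}\,, \qquad P'=p\,, \qquad B'=\sqrt p\,, \qquad
  \beta(0)=\beta'(0)=P(0)=B(0)=0\,,
\]
so that $P=s\beta'-\beta$. These functions depend on time through $\eps$. Primes denote
derivatives in $s$, and dots are taken at fixed $s$. Finally let $c=\beta'(1)-F(1)$.

\begin{lemma}\label{lem:beta}
For $0<s\le1$ we have
\begin{equation}\label{eq:p}
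  \frac1K\,\frac{R^2}{\lambda(R^2+\lambda)} \,\le\, p \,\le\,
  K\,\frac{R^2}{\lambda(R^2+\lambda)}\,, \qquad |sp'|\le\frac{Kp}{\lambda}\,, \qquad
  |\dot p|\le\frac{Kp}{R}\,,
\end{equation}
\begin{equation}\label{eq:c}
  0\le\beta'\le K\log R\,, \qquad \Bigl|c-\frac{\log R}{2\pi}\Bigr|+|\dot c|+|\dot\beta'|
  \,\le\, K\,.
\end{equation}
Moreover $\beta'=F+c$ if $\lambda\le R^2$, and $\beta'\ge F+c$ if $\lambda\le R^4$.
\end{lemma}

\begin{proof}
The function $p_0=sF_0'$ is positive, equals $(4\pi\lambda)^{-1}$ up to an error
$K\lambda^{-2}$, and satisfies $|sp_0'|\le Kp_0/\lambda$. Next, $\varpi(z)$ is comparable
to $(1+z)^{-1}$, $|z\varpi'|\le K\varpi$, and $\dot R=-\frac12$. By iii), the term
involving $F-F_0$ multiplies $p_0$ by a factor $1+\cO(\eps)$, whose derivatives
$s\partial_s$ and $t\partial_t$ are $\cO(\eps)$ and vanish for $\lambda\ge2R^4$. This
proves \eqref{eq:p}.

Since $\beta'(s)=\int_{\lambda(s)}^\infty p\dd\lambda$, splitting the integral at
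$\lambda=R^2$ gives $|\beta'(1)-\frac1{4\pi}\log R^2|\le K$. Also
$|\dot\beta'|\le K\beta'(1)/R$, and \eqref{eq:c} follows. Finally
$\beta'(s)-F(s)-c=\int_s^1(F'-a)$. For $\lambda\le R^4$ we have
$a=\varpi(\lambda/R^2)F'\le F'$, with equality if $\lambda\le R^2$.
\end{proof}

In particular $K^{-1}\lambda^{-2}\le p\le K\lambda^{-1}$. The lower bound, which is
compatible with the integrability of $a$, is what we shall need to control the
diffusion.

\subsection{The effective potential}\label{ssec34}

The stream function of $g$ in the moving frame, and the first variation of the
constrained functional at $g$, are
\[
  \Phi=\psi_g+\frac{\zeta^E}{2\pi}\,y_1\,, \qquad \Theta=\beta'(g)+\Phi+\mu\,,
  \qquad\text{where}\quad \mu=\frac{R}{2\pi}-\frac{\zeta^E}{4\pi}-c\,.
\]
By \eqref{eq:c} we have $1\le\mu\le R$ and $|\dot\mu|\le K$. Also $|\nabla\Phi|\le K$,
and $|\Theta|\le KR$ on the support of $g$.

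\begin{lemma}\label{lem:Theta}
The functions $\Theta$, $\nabla\Theta$, $\Delta\Theta$ and $\dot\Theta$ are $\cO(\eps^M)$
on $D$. In $\Pi_\eps$ we have
\begin{equation}\label{eq:Thetalow}
  \Theta\ge-C\eps^M ~\text{ if } |\xi|\le R^2\,, \qquad
  \Theta\ge\frac{1+y_1}{7} ~\text{ if } |\xi|\ge R^2\,.
\end{equation}
Finally,
\begin{equation}\label{eq:steady}
  \|g\nabla\Phi+\nabla P(g)\|_{L^1}=\cO(\eps^M)\,, \qquad
  \cV[g]=\zeta^E+\cO(\eps^{M-1})\,.
\end{equation}
\end{lemma}

\begin{proof}
For $|\xi|\le R^2$ we have $g=\Omega^E$ and
\[
  \Theta \,=\, \bigl(\beta'(g)-F(g)-c\bigr)+\bigl(\Phi^E+F(\Omega^E)\bigr)+\cO(\eps^\infty)\,,
\]
where the remainder can be differentiated. By Lemma~\ref{lem:beta} the first term is
nonnegative, and vanishes near $D$. To estimate the second one we fix $\xi$ and let the
parameter vary between $0$ and $\eps$. The ratio $\Omega^E/G$ stays in $[\frac12,2]$, so
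by ii) and iii) every derivative of $\Phi^E+F(\Omega^E)$ is bounded by $CR^n$ for some
$n$. Taylor's formula shows that this term is $\cO(\eps^{M+1}R^n)$, and so are its
derivatives $\nabla$, $\Delta$ and $t\partial_t=\frac\eps2\partial_\eps$. This proves the
assertions on $\Theta$ for $|\xi|\le R^2$.

Let now $\xi\in\Pi_\eps$ with $|\xi|\ge R^2$. The function $g_0=\chi(|\xi|/R^2)^2G$ is
radial and nonnegative, with mass $m_0\le1$. By Newton's theorem
$\Delta^{-1}g_0\ge\frac{m_0}{2\pi}\log|\cdot|$, with equality at $\xi^*$. Moreover
$\psi_{g-g_0}=o(1)$ by \eqref{eq:psibd}. As $|\xi|\le|\xi^*|\le|\xi|+1/\eps$, we get
\[
  \psi_g(\xi) \,\ge\, -\frac1{2\pi}\log\Bigl(1+\frac{1}{\eps R^2}\Bigr)-o(1)
  \,=\, -\frac{R}{2\pi}+\frac{\log R}{\pi}-o(1)\,.
\]
Using \eqref{eq:c} we deduce that
$\Theta\ge\frac1{2\pi}\log R-K+\frac{\zeta^E}{2\pi}y_1$, which gives \eqref{eq:Thetalow}.

The field $g\nabla\Phi+\nabla P(g)$ equals $g\nabla\Theta$ on $D$, and is
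$\cO(\eps^\infty)$ in $L^1(D^c)$. This is the first claim in \eqref{eq:steady}. It implies
$\int g\,\partial_1\Phi=\cO(\eps^M)$. Since $\int g\,\partial_1\Delta^{-1}g=0$, we also have
$\int g\,\partial_1\Phi=\frac{\eps}{2\pi}\bigl(\zeta^E\int g-\cV[g]\bigr)$, and the second
claim follows.
\end{proof}

\section{Nonlinear control of the correction}\label{sec:nonlin}

We now estimate the difference $w=f-g$. Theorems~\ref{thm:main} and \ref{thm:orders} will
follow from the next statement, where $\hat\delta=\min(\delta,1)$.

\begin{theorem}\label{thm:NL}
There is an absolute constant $N_0$ such that, if $N\ge N_0$, then for all $\delta>0$ and
all $\eps\le\eps_N$,
\[
  \|w\|_* \,\le\, C\bigl(\eps^{N/2}+\hat\delta\eps^2\bigr)\,, \qquad
  |\zeta-\zeta^E| \,\le\, C\bigl(\eps^{N/2}+\delta\eps^4\bigr)\,.
\]
\end{theorem}

The initial stage $\eps^N\le\delta$ is treated in Section~\ref{ssec41}. For the later
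stage we prove the coercivity of the energy-Casimir functional in Section~\ref{ssec42},
and we compute its evolution in Sections~\ref{ssec43} and \ref{ssec44}.

\subsection{The initial stage}\label{ssec41}

\begin{proposition}\label{prop:early}
If $\eps^N\le\delta$, then $Z-\bar Z=\cO(\eps^\infty)$, $\|w\|_*\le C\hat\delta\eps^2$, and
$|\zeta-\zeta^E|\le C\delta\eps^4$.
\end{proposition}

\begin{proof}
We apply Theorem~\ref{thm:DGw} with $\sigma=1-1/N$, so that $(3+\sigma)/(1-\sigma)=M-1$.
If $\delta\le\delta_0$ we have $\eps^2\le\delta^{2/N}<\delta^{1-\sigma}$ and
$\delta^{-1}\eps^{M+1}\le\delta\eps^2$, hence
\begin{equation}\label{eq:early}
  \|\bar\Omega-\Omega^E\|_{(n)} \,\le\, C_n\hat\delta\eps^2\,, \qquad n\in\NN\,.
\end{equation}
If $\delta>\delta_0$, the same bound follows from Lemma~\ref{lem:moderate} in the appendix.

In particular all moments of $\bar\Omega$ are bounded. Since $\phi(x)=x_2$ for
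$x_1\ge\frac14$ and $|x_2|\le1$, the function \eqref{def:J} satisfies
$J(z,t)=\bar Z-z+\cO(\eps^\infty)$ for $|z-\bar Z|\le\frac12$. Therefore
$Z-\bar Z=\cO(\eps^\infty)$. Under our assumption, any term $\cO(\eps^{N+4})$ is bounded by
$C\hat\delta\eps^4$. It follows that $\Omega$ also satisfies \eqref{eq:early}, and that its
first moments are $\cO(\eps^\infty)$. The integral of $(1+|y_1|)\Omega$ outside $\Pi_\eps$
is $\cO(\eps^\infty)$ as well, which gives the bound on $w$.

We next use \eqref{eq:Kexp} with $n=2$. The terms $j=0,1$ contribute $\cO(\eps^\infty)$ to
$\cV[\Omega]-\cV[\Omega^E]$, and the remainder contributes at most
$C\eps^2\|\Omega-\Omega^E\|_{(2)}$. So $\cV[\Omega]=\zeta^E+\cO(\delta\eps^4)$ by
\eqref{eq:steady}. Finally, \eqref{eq:zeta} reads
$\zeta\,(1+\cO(\eps^\infty))=\cV[\Omega]+\delta\,\cO(\eps^\infty)$.
\end{proof}

\subsection{The energy-Casimir functional}\label{ssec42}

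We define
\[
  \cF[q]=\int\beta(q)-E[q]\,, \qquad
  h=\beta(f)-\beta(g)-\beta'(g)w=\int_g^f(f-s)\,a(s)\dd s\,\ge\,0\,.
\]
Let $\mathfrak m=1-\int f\ge0$ be the circulation lost through the axis. We measure the
size of the perturbation by
\[
  H \,=\, \int h+\int_{D^c}(1+y_1)f+\mathfrak m+\eps^N\,.
\]
Because of the last term, any error $\cO(\eps^{N+1})$ is $o(H)$. From \eqref{eq:f},
\eqref{eq:gmom} and the parity of $g$ we get
\begin{equation}\label{eq:wmom}
  \int w=-\mathfrak m+\cO(\eps^\infty)\,, \quad \int y_1w=\cO(\eps^\infty)\,, \quad
  \int\phi(y)w=0\,, \quad \int_{D^c}(1+y_1)|w|\le2H\,.
\end{equation}
In Sections~\ref{ssec42}--\ref{ssec44} we consider a time at which
\begin{equation}\label{eq:boot}
  \delta\le\eps^N \qquad\text{and}\qquad H\le\eps^3\,.
\end{equation}

\begin{proposition}\label{prop:coer}
Under assumption \eqref{eq:boot},
\begin{equation}\label{eq:coer}
  \|w\|_*+|\zeta-\zeta^E| \,\le\, K\sqrt H\,, \qquad
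  \cF[f]-\cF[g]+\eps^N \,\ge\, H/K\,.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: Decomposition of $w$.} Let $w_1$ be the restriction of $w$ to the set
$\{\xi\in D:|w|\le g/R\}$, and let $w_2=w-w_1$. If $\xi\in D$ and $|s-g|\le g/R$, then
$a(s)=F'(s)=(1+o(1))A(\xi)$. Hence $h=(\frac12+o(1))Aw^2$ on that set. On the rest of $D$,
the convexity of $h$ with respect to $w$ gives $h\ge|w|Ag/(3R)\ge|w|/(KR^3)$. Taking
\eqref{eq:wmom} into account, we obtain
\begin{equation}\label{eq:w12}
  \int Aw_1^2\le(2+o(1))\int h\,, \qquad \|w_2\|_{L^2}^2\le\|w_2\|_*\le KR^3H\,,
\end{equation}
where we used $|w|\le1$. As $A\ge1$ and $1/A$ is integrable, we have
$\|w_1\|_*+\|w_1\|_{L^2}\le K\sqrt H$. In view of \eqref{eq:boot} this proves that
$\|w\|_*\le K\sqrt H$.

On the support of $g$ we have $\partial_2\phi=1$ and $\Delta\phi=0$. Since $\cK$ is bounded,
\eqref{eq:zeta} with $q=f$ and \eqref{eq:steady} give
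$|\zeta-\zeta^E|\le K\|w\|_{L^1}+C\eps^{M-1}\le K\sqrt H$.

\smallskip\noindent
{\it Step 2: The energy of $w$.} By \eqref{eq:psibd} and \eqref{eq:w12},
\[
  |E[w]-E[w_1]| \,\le\, \|w_2\|_{L^1}\|\psi_{w_1+w_2/2}\|_{L^\infty}
  \,\le\, KR^5H^{3/2} \,=\, o(H)\,.
\]
On $D$ we have $y_1=\frac12+\eps\xi_1$ and $\phi(y)=\eps\xi_2$, so \eqref{eq:wmom} and
\eqref{eq:w12} imply
\[
  \Bigl|\int w_1\Bigr|+\eps\,\Bigl|\int\xi w_1\Bigr| \,\le\, KR^3H\,, \qquad\text{hence}\quad
  R\,\Bigl|\int w_1\Bigr|^2+\Bigl|\int\xi w_1\Bigr|^2=o(H)\,.
\]
Moreover $\log|\xi-\eta^*|=R+o(1)$ on $D\times D$. Therefore
$E[w_1]=-\frac12\int w_1\Delta^{-1}w_1+o(H)$, and Proposition~\ref{prop:GS} yields
\begin{equation}\label{eq:Ew}
  E[w] \,\le\, (1-\kappa)\int h+o(H)\,.
\end{equation}

\smallskip\noindent
{\it Step 3: The vorticity outside the core.} Expanding $\cF$ and using \eqref{eq:wmom},
we find
\begin{align*}
  \cF[f]-\cF[g] \,&=\, \int h-E[w]+\int(\beta'(g)+\psi_g)\,w \\
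  \,&=\, \int h-E[w]+\int\Theta w+\mu\,\mathfrak m+\cO(\eps^\infty)\,.
\end{align*}
We have $\int\Theta g=\cO(\eps^M)$ by Lemma~\ref{lem:Theta}. Since $f\ge0$, it follows from
\eqref{eq:Thetalow} and \eqref{eq:Ew} that
\begin{equation}\label{eq:Flow}
  \cF[f]-\cF[g] \,\ge\, \kappa\int h+\frac17\int_{|\xi|>R^2}(1+y_1)f+\mathfrak m-o(H)\,.
\end{equation}
It remains to control the annulus $R<|\xi|\le R^2$, where $y_1\le1$ and
$g\le s_1:=\e^{-R^2/4}$. Let $s_2=\e^{-R^2/8}$. At the points of the annulus where
$f\ge2s_2$, estimate \eqref{eq:p} gives $h\ge\frac f2\int_{s_1}^{s_2}a\dd s\ge f/K$. Thus
$f\le Kh+2s_2$ in the whole annulus, and the integral of $(1+y_1)f$ there is at most
$K\int h+\cO(\eps^\infty)$. Together with \eqref{eq:Flow}, this proves \eqref{eq:coer}.
\end{proof}

\subsection{The effect of diffusion}\label{ssec43}

The next estimate is the core of the argument. We stress that its constant does not depend
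on $N$.

\begin{proposition}\label{prop:diff}
We have
\begin{equation}\label{eq:diff}
  \Dt\bigl(\cF[f]-\cF[g]\bigr) \,\le\, \cI+KH\,, \qquad\text{where}\quad
  \cI \,=\, \int_D\bigl(a(g)\,r+\psi_r\bigr)\,w\,.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: The balance law.} Let $q=f$ or $q=g$, and set $r_f=0$, $r_g=r$. We regard
$\mathsf q=q/t$ as a function of $(y,t)$ on the fixed half-plane $\Pi$. It vanishes on the
boundary, $\psi_q$ solves the Dirichlet problem $\Delta_y\psi_q=\mathsf q$, and
\[
  \cF[q] \,=\, \int_\Pi\Bigl(\frac1t\,\beta(t\mathsf q)+\frac12\,\mathsf q\,\psi_q\Bigr)\dd y\,.
\]
For $q=g$ we have $\partial_t\mathsf q=\Delta_y\mathsf q-t^{-2}r$. For $q=f$ we have
$\partial_t\mathsf q=\Delta_y\mathsf q+\delta^{-1}\{\psi_f+\frac{\zeta}{2\pi}y_1,\mathsf q\}_y$,
and the bracket integrates to zero against both $\beta'(t\mathsf q)$ and $\psi_f$. Therefore
\begin{equation}\label{eq:balance}
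  \Dt\cF[q] \,=\, \int\Bigl(\dot\beta(q)+P(q)+q^2-a(q)|\nabla q|^2\Bigr)
  -\int(\beta'(q)+\psi_q)\,r_q\,,
\end{equation}
where the first integral is taken over $\{q>0\}$. There is no boundary term because
$\beta'(0)=0$. To justify the identity $\int\beta'(q)\Delta q=-\int a(q)|\nabla q|^2$ in
$\Pi_\eps$, one replaces $\beta'(s)$ with $\int_0^s\min(a,n)$ and lets $n\to\infty$, using
dominated and monotone convergence.

Applying the inverse Dirichlet Laplacian to the equation for $g/t$, we also find
$\dot\psi_g-\frac12\xi\cdot\nabla\psi_g=g-\psi_r$. Hence
\begin{equation}\label{eq:psidot}
  (t\partial_t+\cL^*)\psi_g=2g-\psi_r\,, \qquad\text{while}\qquad
  (t\partial_t+\cL^*)y_1=0\,.
\end{equation}

\smallskip\noindent
{\it Step 2: Completing the square.} We introduce the compactly supported vector field
\[
  b \,=\, \chi(|\xi|/R^2)\,\sqrt{p(\Omega^E)}\;\nabla\log\Omega^E\,.
\]
On its support $|\nabla\log\Omega^E|^2\le K\lambda(\Omega^E)$ and
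$|\Delta\log\Omega^E|\le K$, so that $|b|+|\dv b|\le K$ by \eqref{eq:p}. Where $q>0$ we can
write
\[
  a(q)|\nabla q|^2 \,=\, \frac{|\nabla B(q)|^2}{q} \,=\,
  \frac{|\nabla B(q)-qb|^2}{q}+2b\cdot\nabla B(q)-|b|^2q\,.
\]
Let $\cD[q]\ge0$ be the integral of the first term on the right. After an integration by
parts, \eqref{eq:balance} becomes
\[
  \Dt\cF[q] \,=\, \int S(q,\xi)-\cD[q]-\int(\beta'(q)+\psi_q)\,r_q\,,
\]
where
\[
  S(s,\xi) \,=\, \dot\beta(s)+P(s)+s^2+2B(s)\dv b+|b|^2s\,.
\]
Since $\nabla B(g)=gb$ on $D$, we have
$\cD[g]\le K\int_{D^c}(|\nabla\sqrt g|^2+g)=\cO(\eps^\infty)$. By \eqref{eq:gmom} and
Lemma~\ref{lem:Theta},
$\int(\beta'(g)+\psi_g)r=\int\Theta r+\cO(\eps^\infty)=\cO(\eps^M)$. Discarding $\cD[f]$, we
arrive at
\begin{equation}\label{eq:SfSg}
  \Dt\bigl(\cF[f]-\cF[g]\bigr) \,\le\, \int\bigl(S(f,\xi)-S(g,\xi)\bigr)+\cO(\eps^M)\,.
\end{equation}

\smallskip\noindent
{\it Step 3: The nonlinear part.} We compute
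\[
  \partial_sS=\dot\beta'+p+2s+2\sqrt p\,\dv b+|b|^2\,, \qquad
  s\,\partial_s^2S=\dot p+sp'+2s+\frac{sp'}{\sqrt p}\,\dv b\,.
\]
The bound $\lambda^{-2}\le Kp$ implies $s\le Kp$ and
$|sp'|/\sqrt p\le K\sqrt p/\lambda\le Kp$. Lemma~\ref{lem:beta} thus shows that
$|\partial_sS|\le K$ and $|\partial_s^2S|\le Ka(s)$, for all $\xi$ and all $s\in(0,1]$.
Setting $\ell=\partial_sS(g,\xi)$, we obtain from Taylor's formula the pointwise bounds
\begin{equation}\label{eq:Taylor}
  S(f,\xi)-S(g,\xi) \,\le\, \ell w+Kh\,, \qquad |\ell|\le K\,.
\end{equation}

\smallskip\noindent
{\it Step 4: The linear part.} On $D$ we have $b=B'(g)\nabla g/g$. As $a=(B')^2/s$, this
gives $2B'(g)\dv b+|b|^2=2a(g)\Delta g+a'(g)|\nabla g|^2$, and therefore
\begin{align*}
  \ell \,&=\, \dot\beta'(g)+a(g)\,g+2a(g)\Delta g+a'(g)|\nabla g|^2+2g \\
  \,&=\, (t\partial_t+\cL^*)\bigl[\beta'(g)\bigr]+a(g)\,r+2g\,.
\end{align*}
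We substitute $\beta'(g)=\Theta-\psi_g-\frac{\zeta^E}{2\pi}y_1-\mu$ and use
\eqref{eq:psidot} together with Lemma~\ref{lem:Theta}. The result is
\[
  \ell \,=\, a(g)\,r+\psi_r-\dot\mu-\frac{\dot\zeta^E}{2\pi}\,y_1+\cO(\eps^M)
  \qquad\text{on } D\,.
\]
Here $|\dot\mu|+|\dot\zeta^E|\le K$. By \eqref{eq:wmom}, the three quantities $|\int_Dw|$,
$|\int_Dy_1w|$ and $\int_{D^c}|w|$ are bounded by $KH$. Hence $\int\ell w\le\cI+KH$, and
\eqref{eq:diff} follows from \eqref{eq:SfSg} and \eqref{eq:Taylor}.
\end{proof}

\subsection{Averaging the linear term}\label{ssec44}

A direct estimate of $\cI$ only gives $C\eps^2\sqrt H$, which is not sufficient. We remove
this term with the help of the viscous profiles of Proposition~\ref{prop:DG}. Define the
test function
\[
  k \,=\, \chi(|\xi|/R)\,\bigl(F'(\Omega^E)\,\Omega^{NS}+\Phi^{NS}\bigr)\,.
\]
By ii) and iii), the functions $k$, $\nabla k$, $\nabla^2k$, $\cL^*k$ and $\dot k$ are
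$\cO(\eps^2R^n)$ for some $n$, hence $\cO(\eps)$.

\begin{lemma}\label{lem:corr}
Under assumption \eqref{eq:boot}, we have $\displaystyle\delta\,\Dt\int kf=\cI+o(H)$.
\end{lemma}

\begin{proof}
On $D$ we know that $F'(g)=a(g)$, and that both $\nabla\Phi$ and $\nabla\Phi^E$ are equal to
$-a(g)\nabla g+\cO(\eps^M)$. Using iv) we find there
\begin{align*}
  \{g,k\} \,&=\, a(g)\{g,\Omega^{NS}\}+\{g,\Phi^{NS}\} \\
  \,&=\, -\{\Phi^E,\Omega^{NS}\}-\{\Phi^{NS},\Omega^E\}+\cO(\eps^M)\,G
  \,=\, r+\cO(\eps^M)\,G\,.
\end{align*}
Outside $D$ both $\{g,k\}$ and $r$ are negligible, so that
$\|\{g,k\}-r\|_{(1)}=\cO(\eps^M)$.

We apply \eqref{eq:weak} to the odd extension of $k$ and expand $f=g+w$. Since
$\delta\int(\dot k+\cL^*k)f=\cO(\eps^{N+1})$, we get
\begin{align*}
  \delta\,\Dt\int kf \,=\, &-\int g\{\Phi,k\}-\int w\{\Phi,k\}-\int g\{\psi_w,k\} \\
  &-\int w\{\psi_w,k\}-\frac{\eps(\zeta-\zeta^E)}{2\pi}\int f\,\partial_2k+o(H)\,.
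\end{align*}
The first term equals $\int\{P(g),k\}+\cO(\eps^M)=\cO(\eps^M)$ by \eqref{eq:steady}. In the
second one, the region $D^c$ contributes $\cO(\eps H)$. On $D$ we have $a(g)G\le K$, so
that $-\{\Phi,k\}=a(g)r+\cO(\eps^M)$. The second term is thus $\int_Da(g)\,rw+o(H)$.

By \eqref{eq:psibd} we have $\|\psi_w\|_{L^\infty}\le KR$ and $\|\psi_r\|_{L^\infty}=o(1)$. The
third term is therefore
\[
  \int\psi_w\{g,k\} \,=\, \int\psi_w\,r+o(H) \,=\, \int\psi_r\,w+o(H)
  \,=\, \int_D\psi_r\,w+o(H)\,.
\]
The fourth term is $\cO(\eps\|w\|_{L^1}^2)=o(H)$, by \eqref{eq:sym} and \eqref{eq:coer}.
Finally $\int g\,\partial_2k=-\int\xi_1\{g,k\}=\cO(\eps^M)$ by \eqref{eq:gmom}, hence
$|\int f\,\partial_2k|\le C\sqrt H$. In view of \eqref{eq:coer} the last term is
$\cO(\eps H)$.
\end{proof}

\subsection{Conclusion of the proofs}\label{ssec45}

\begin{proof}[Proof of Theorem~\ref{thm:NL}]
Let $t_*=\delta^{2/N}$ be the time at which $\eps^N=\delta$. Proposition~\ref{prop:early}
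covers the times $t\le t_*$, so we suppose that $t_*<\eps_N^2$ and work on
$[t_*,\eps_N^2]$. We set
\[
  \cE \,=\, \cF[f]-\cF[g]-\delta\int kf+\eps^N\,,
\]
and we note that $\delta\int kf=\cO(\eps^{N+1})$. As long as $H\le\eps^3$,
Propositions~\ref{prop:coer}, \ref{prop:diff} and Lemma~\ref{lem:corr} give
\[
  H\le K_0\,\cE\,, \qquad \dot\cE\le K_0\,\cE+\frac N2\,\eps^N\,,
\]
for some absolute constant $K_0\ge1$. We choose an integer $N_0\ge4K_0$. If $N\ge N_0$, then
\begin{equation}\label{eq:gronwall}
  \Dt\bigl(\cE-2\eps^N\bigr) \,\le\, K_0\,\cE-\frac N2\,\eps^N \,\le\,
  K_0\bigl(\cE-2\eps^N\bigr)\,.
\end{equation}

At time $t_*$ we have $\|w\|_*\le C\eps^{N+2}$ by Proposition~\ref{prop:early}. Since
$\beta'+|\psi_g|\le KR$ and $E[w]\ge0$, both $H-\eps^N$ and $\cF[f]-\cF[g]$ are at most
$KR\|w\|_*+\cO(\eps^\infty)$. Thus $H\le2\eps^N$ and $\cE\le2\eps^N$ at $t=t_*$. By
\eqref{eq:gronwall} the inequality $\cE\le2\eps^N$ persists as long as $H\le\eps^3$, and it
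implies $H\le2K_0\eps^N\le\eps^3/2$. As $H$ is continuous in time, these bounds hold on the
whole interval. We conclude using \eqref{eq:coer}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:orders}]
By symmetry,
\begin{equation}\label{eq:back}
  \Gamma^{-1}\|\omega-\omega[\Omega^E,Z]\|_{L^1} \,=\, 2\|w\|_{L^1}+\cO(\eps^\infty)\,.
\end{equation}
Let $\eps_0=\eps_{N_0}$. For $\eps\le\eps_0$, estimate \eqref{eq:main} follows from
\eqref{eq:back} and Theorem~\ref{thm:NL} with $N=N_0\ge4$. For $\eps\ge\eps_0$ it holds
because its left-hand side is at most $4$. That $Z(t)\to0$ as $t\to0$ follows from
Proposition~\ref{prop:early} and \eqref{eq:gauss}.

Given $m$, we take $N\ge\max(N_0,2m+2)$ and obtain \eqref{eq:orders1}, \eqref{eq:orders2} for
$\eps\le\eps_N$. If $\eps_N<\eps\le\eps_0$ it suffices to increase $C_m$, since the
left-hand side of \eqref{eq:orders1} is bounded and $|\zeta|\le C(1+\delta\eps^4)$ by the
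case $N=N_0$.

To prove \eqref{eq:speed} we identify the first coefficients of $\zeta^E$. In complex
notation let $Q_j=\int\xi^j\,\Omega^E$. By property i) these moments are real, and
\[
  Q_0=1\,, \quad Q_1=0\,, \quad Q_2=-\pi\alpha\eps^2+\cO(\eps^4)\,, \quad
  Q_j=\cO(\eps^3) ~\text{ for } j\ge3\,.
\]
Using \eqref{eq:steady} and \eqref{eq:Kexp} with $n=6$, we find
\[
  \zeta^E \,=\, \sum_{j=0}^5(-\eps)^j\sum_{i=0}^j\binom jiQ_iQ_{j-i}+\cO(\eps^6)
  \,=\, 1-2\pi\alpha\eps^4+\cO(\eps^6)\,.
\]
So \eqref{eq:speed} is the case $m=5$ of \eqref{eq:orders2}.
\end{proof}

\begin{remark}\label{rem:opt}
Let $z\in\RR$ be any height, and set $\tau=(z-Z)/\eps$. By \eqref{eq:orders1} with $m=2$,
\[
  \Gamma^{-1}\|\omega-\omega[G,z]\|_{L^1} \,\ge\,
  2\,\|G+\eps^2\Omega_2^E-G(\cdot-\tau e_2)\|_{L^1}-C(\eps^3+\delta\eps^2)\,.
\]
If the norm on the right is at most $\eps^2$, then $|\tau|\le C\eps^2$. The even part of the
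function inside that norm is then $\eps^2\Omega_2^E+\cO(\eps^4)$ in $L^1$. Since
$\Omega_2^E\ne0$, the left-hand side is in all cases bounded from below by a fixed multiple
of $\eps^2$ when $\eps$ and $\delta$ are small.
\end{remark}

\section{The wake and the center of vorticity}\label{sec:wake}

This section contains the proof of Theorem~\ref{thm:wake}. By \eqref{eq:dom}, a fraction of
the vorticity that does not depend on $\delta$ lies outside any bounded set. We show that it
is swept backward at almost the speed of the dipole.

We work in the variable $y=x-Ze_2$, and we let $W=2\pi\delta u-\zeta e_2$, so that
\[
  \partial_t\rho+\frac{1}{2\pi\delta}\,W\cdot\nabla\rho \,=\, \Delta\rho\,, \qquad
  \delta u=-\nabla^\perp\Delta^{-1}v\,.
\]
Since $\|v\|_{L^1}\le2$, the part of $v$ located in the unit disk contributes at most $2/9$
to $|2\pi\delta u|$ when $|y|\ge10$. The remaining part $v_{\rm out}$ satisfies
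$\|v_{\rm out}\|_{L^1}\le C(\eps^3+\delta\eps^2)$ by \eqref{eq:orders1}, and
$\|v_{\rm out}\|_{L^\infty}\le\eps^{-2}$ by \eqref{eq:dom}. Its contribution is at most
$C\|v_{\rm out}\|_{L^1}^{1/2}\|v_{\rm out}\|_{L^\infty}^{1/2}\le C(\eps+\delta)^{1/2}$. Using
also \eqref{eq:speed}, we see that for small $\eps_1,\delta_1$
\begin{equation}\label{eq:W}
  |W+e_2| \,\le\, \tfrac14 \qquad\text{when}\quad |y|\ge10\,.
\end{equation}

Let $\Upsilon$ be a smooth convex function with $\Upsilon=0$ on $(-\infty,0]$ and
$\Upsilon'=1$ on $[1,\infty)$. We use the test function
\[
  \varphi(y) \,=\, \Upsilon(-y_2-10)-\Upsilon(y_2+y_1-20)-\Upsilon(y_2-y_1-20)\,.
\]
Each term vanishes for $|y|\le10$, the Laplacian of $\varphi$ is bounded, and
$\varphi\le21-y_2$. By \eqref{eq:W} we have $W\cdot\nabla\varphi\ge0$ everywhere, and
$W\cdot\nabla\varphi\ge\frac12$ outside the triangle $T=\{-11\le y_2\le21-|y_1|\}$. It thus
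follows from \eqref{eq:dom} that
\[
  \frac{\rm d}{{\rm d}t}\int\varphi\rho\dd y \,\ge\,
  \frac{1}{4\pi\delta}\int_{T^c}\rho\dd y-C \,\ge\,
  \frac{1}{4\pi\delta}\,\e^{-|T|/(4\pi t)}-C\,.
\]
The integral on the left tends to zero as $t\to0$. Integrating in time we obtain
\[
  Z-\bar Z \,=\, -\int y_2\,\rho\dd y \,\ge\, \int\varphi\rho\dd y-21 \,\ge\,
  \frac{t}{8\pi\delta}\,\e^{-|T|/(2\pi t)}-C\,,
\]
which implies \eqref{eq:wake}.

If $\eps^2\ge2C_1/\log(1/\delta)$ and $\delta_1$ is small, then
$Z-\bar Z\ge\delta^{-1/2}-C_1\ge1$. In that case
$\Gamma^{-1}\|\omega[G,Z]-\omega[G,\bar Z]\|_{L^1}=4+\cO(\eps^\infty)$, and the last assertion
of Theorem~\ref{thm:wake} follows from \eqref{eq:main} after decreasing $\eps_1$. \qed

\appendix

\section{Moderate Reynolds numbers}\label{sec:appendix}

When $\delta$ is bounded from below, the entropy method of Gallay and Wayne \cite{GW} provides
the estimate that was used in Proposition~\ref{prop:early}.

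\begin{lemma}\label{lem:moderate}
For any $\delta_0>0$ and $n\in\NN$ there is $C>0$ such that
$\|\bar\Omega-G\|_{(n)}\le C\eps^2$ whenever $\delta\ge\delta_0$ and $\eps\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:gauss} we have $|\bar Z|\le C\eps$, hence $\bar\Omega\le C\e^{-|\xi|^2/16}$. In
particular the relative entropy $\cH=\int\bar\Omega\log(\bar\Omega/G)$ is bounded. Since
$\int(\bar\Omega^{1/2}-G^{1/2})^2\le\cH$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:hell}
  \|\bar\Omega-G\|_{(n)} \,\le\, C_n\sqrt{\cH}\,.
\end{equation}

The function $\bar\Omega$ solves \eqref{eq:resc} with $2\pi\delta\bar Z'$ in place of $\zeta$.
We decompose
\[
  \nabla^\perp\psi_{\bar\Omega} \,=\, \nabla^\perp\Delta^{-1}\bar\Omega-\frac{\eps}{2\pi}\,e_2-Y\,,
  \qquad
  Y(\xi)=\frac1{2\pi}\int\Bigl(\frac{(\xi-\eta^*)^\perp}{|\xi-\eta^*|^2}-\eps e_2\Bigr)
  \bar\Omega(\eta)\dd\eta\,.
\]
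The field $Y$ is bounded and divergence free. For $|\xi|,|\eta|\le1/(4\eps)$ its kernel is
$\cO(\eps^2(|\xi|+|\eta|))$, and the Gaussian bound implies $|Y|\le C\eps^2(1+|\xi|)^2$ on
$\RR^2$. We also have $\int\bar\Omega\,\xi\cdot\nabla^\perp\Delta^{-1}\bar\Omega=0$,
$\int\xi\,\bar\Omega=0$, and $\int G\,\xi\cdot Y=0$. Consequently
\[
  \dot\cH \,=\, -\int\bar\Omega\,\Bigl|\nabla\log\frac{\bar\Omega}{G}\Bigr|^2
  +\frac1{2\delta}\int(\bar\Omega-G)\,\xi\cdot Y
  \,\le\, -\cH+C\eps^2\sqrt{\cH} \,\le\, -\frac12\,\cH+Ct^2\,,
\]
where we used the logarithmic Sobolev inequality and \eqref{eq:hell}. As $t^{1/2}\cH\to0$ when
$t\to0$, integration gives $\cH\le Ct^2=C\eps^4$. The lemma now follows from \eqref{eq:hell}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AbeChoi}
{\sc K.~Abe and K.~Choi}, {\em Stability of Lamb dipoles}, Arch. Ration. Mech. Anal., 244
(2022), pp.~877--917.

\bibitem{Arnold}
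{\sc V.~Arnold}, {\em Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension
infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier, 16
(1966), pp.~319--361.

\bibitem{BNL}
{\sc G.~R. Burton, H.~J. Nussenzveig~Lopes, and M.~C. Lopes~Filho}, {\em Nonlinear stability
for steady vortex pairs}, Commun. Math. Phys., 324 (2013), pp.~445--463.

\bibitem{CL}
{\sc E.~A. Carlen and M.~Loss}, {\em Optimal smoothing and decay estimates for viscously
damped conservation laws, with applications to the 2-D Navier-Stokes equation}, Duke Math. J.,
81 (1995), pp.~135--157.

\bibitem{CeSeis}
{\sc S.~Ceci and C.~Seis}, {\em On the dynamics of vortices in viscous 2D flows}, Math. Ann.,
388 (2024), pp.~1937--1967.

\bibitem{ChZh}
{\sc X.~Chen and Z.~Zhang}, {\em Double exponential growth for the Euler equation on the whole
plane}. Preprint, arXiv:2611.11705, 2026.

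\bibitem{CJY}
{\sc K.~Choi, I.-J. Jeong, and Y.~Yao}, {\em Stability of vortex quadrupoles with odd-odd
symmetry}. Preprint, arXiv:2409.19822, 2024.

\bibitem{DelRos}
{\sc I.~Delbende and M.~Rossi}, {\em The dynamics of a viscous vortex dipole}, Phys. Fluids, 21
(2009), 073605.

\bibitem{DD}
{\sc M.~Dolce and M.~Donati}, {\em Viscous vortex crystals}. Preprint, arXiv:2602.23134, 2026.

\bibitem{DG}
{\sc M.~Dolce and T.~Gallay}, {\em The long way of a viscous vortex dipole}, Arch. Ration.
Mech. Anal.; arXiv:2407.13562.

\bibitem{DT}
{\sc M.~Dolce and A.~Tirotta}, {\em Long-time dynamics of viscous Gr\"obli triangles}.
Preprint, arXiv:2610.30038, 2026.

\bibitem{GaGa}
{\sc I.~Gallagher and T.~Gallay}, {\em Uniqueness for the two-dimensional Navier-Stokes
equation with a measure as initial vorticity}, Math. Ann., 332 (2005), pp.~287--327.

\bibitem{GGL}
{\sc I.~Gallagher, T.~Gallay, and P.-L. Lions}, {\em On the uniqueness of the solution of the
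two-dimensional Navier-Stokes equation with a Dirac mass as initial vorticity}, Math. Nachr.,
278 (2005), pp.~1665--1672.

\bibitem{Gallay11}
{\sc T.~Gallay}, {\em Interaction of vortices in weakly viscous planar flows}, Arch. Ration.
Mech. Anal., 200 (2011), pp.~445--490.

\bibitem{GSarnold}
{\sc T.~Gallay and V.~\v{S}ver\'ak}, {\em Arnold's variational principle and its application to
the stability of planar vortices}, Anal. PDE, 17 (2024), pp.~681--722.

\bibitem{GSring}
{\sc T.~Gallay and V.~\v{S}ver\'ak}, {\em Vanishing viscosity limit for axisymmetric vortex
rings}, Invent. Math., 237 (2024), pp.~275--348.

\bibitem{GW}
{\sc T.~Gallay and C.~E. Wayne}, {\em Global stability of vortex solutions of the
two-dimensional Navier-Stokes equation}, Commun. Math. Phys., 255 (2005), pp.~97--129.

\bibitem{Grenier}
{\sc E.~Grenier}, {\em On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure
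Appl. Math., 53 (2000), pp.~1067--1091.

\bibitem{HNF}
{\sc U.~Habibah, H.~Nakagawa, and Y.~Fukumoto}, {\em Finite-thickness effect on speed of a
counter-rotating vortex pair at high Reynolds number}, Fluid Dyn. Res., 50 (2018), 031401.

\bibitem{KrXu}
{\sc R.~Krasny and L.~Xu}, {\em Vorticity and circulation decay in the viscous Lamb dipole},
Fluid Dyn. Res., 53 (2021).

\bibitem{Mar98}
{\sc C.~Marchioro}, {\em On the inviscid limit for a fluid with a concentrated vorticity},
Commun. Math. Phys., 196 (1998), pp.~53--65.

\bibitem{Schochet}
{\sc S.~Schochet}, {\em The weak vorticity formulation of the 2-D Euler equations and
concentration-cancellation}, Comm. Partial Differential Equations, 20 (1995), pp.~1077--1104.

\bibitem{ZZ}
{\sc P.~Zhang and Y.~Zhang}, {\em Long time evolution of a pair of 2D viscous point vortices}.
Preprint, arXiv:2510.03991, 2025.

\end{thebibliography}

\end{document}
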